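# When is a collapsed Anosov flow not collapsed?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fenley and Potrie proved that a chain-transitive partially hyperbolic diffeomorphism of a 3-manifold with fundamental group of exponential growth is a factor of a self orbit equivalence of an Anosov flow. Under the same hypotheses, we determine exactly when this semiconjugacy is a conjugacy, and we show that dynamical coherence implies plaque expansivity. It follows that the volume-preserving Dehn twist examples of Bonatti, Gogolev and Potrie are dynamically coherent. We also construct a path of partially hyperbolic diffeomorphisms along which coherence is lost.

## 1. Introduction

Throughout, $f$ is a $C^1$ partially hyperbolic diffeomorphism of a closed 3-manifold $M$, with splitting $E^s\oplus E^c\oplus E^u$. It is *(dynamically) coherent* if it preserves foliations tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. A coherent $f$ is *plaque expansive* if, for small $\varepsilon$, any two bi-infinite $\varepsilon$-pseudo-orbits that jump only within center plaques and stay $\varepsilon$-close lie in the same center plaques.

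### Known results

**Theorem FP** ([FP, Theorems A, 2.9, 3.3]). *Let $f$ be chain-transitive and let $\pi_1(M)$ have exponential growth. Then $f$ is a strong collapsed Anosov flow. That is, there are a transitive Anosov flow $\varphi$, a self orbit equivalence $\beta$ of $\varphi$, and a continuous map $h$ homotopic to the identity such that*
$$f\circ h=h\circ\beta .$$
*The map $h$ sends orbits to center leaves, and weak stable and unstable leaves to the leaves of center-stable and center-unstable branching foliations. These are the only invariant branching foliations, also after passing to finite covers and iterates.*

We call $f$ *modelled* if it satisfies this conclusion. Fenley, Hammerlindl and Potrie have announced an extension of the classification without chain transitivity (see [FP]). The conclusion is again a semiconjugacy.

Barthelmé, Fenley and Potrie ask when $h$ is a homeomorphism [BFP, §2.4]. To our knowledge, the following was known.

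* Discretized Anosov flows, which correspond to trivial $\beta$, are coherent and plaque expansive [Ma].
* If $M$ is hyperbolic and $f$ is coherent, an iterate of $f$ is a discretized Anosov flow [BFFP1].
* If $M$ is Seifert and the action on the base has a pseudo-Anosov component, $f$ is incoherent [BGHP, BFFP2]. The Dehn twist examples of [BGP] are explicitly left open in [BFFP2].
* Coherent examples with no trivial power of $\beta$ were known only for non-transitive flows [BPP, BZ].

### New results

By geometrization and Nielsen–Thurston theory (see [AFW]), a finite cover and an iterate put the model in the following *normal form*. The manifold is orientable, the weak foliations are transversely oriented, and $\beta$ preserves these orientations. Either $M$ is a torus bundle, or $\beta$ is homotopic to a homeomorphism $\Psi$ that preserves each torus, and its sides, in a finite and possibly empty family $\mathcal T$. This family consists of the JSJ tori and the vertical tori over reducing curves. Each complementary piece is of one of three kinds.

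* **(H)** It is hyperbolic, and $\Psi$ induces the trivial outer automorphism of its fundamental group.
* **(S)** It is a circle bundle over an orientable surface with $\chi<0$. The map $\Psi$ preserves the fiber class and is homotopically trivial on the base.
* **(A)** It is as in (S), except that $\Psi$ is pseudo-Anosov on the base.

If $Y\subset\widetilde M$ is a lifted piece of kind (H), a unique lift $g_Y$ of $\beta$ commutes with the stabilizer of $Y$.

**Definition.** The map $\beta$ is of *twist type* if there is no piece of kind (A) and every $g_Y$ preserves some orbit of the lifted flow. On a torus bundle, every $\beta$ is of twist type.

Further iteration does not affect this property, by Brouwer's fixed point theorem for orientation-preserving plane homeomorphisms with a periodic point, applied to the orbit space.

**Theorem 1.** *Let $f$ be chain-transitive and let $\pi_1(M)$ have exponential growth, or more generally let $f$ be modelled. The following are equivalent.*

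1. *The map $h$ is a homeomorphism, so that it conjugates $\beta$ to $f$.*
2. *$f$ is coherent.*
3. *$f$ is coherent and plaque expansive.*
4. *$\beta$ is of twist type, and $h^{-1}(x)$ is a single point for every periodic point $x$ of $f$.*

The stability theorem for plaque expansive systems [HPS, Theorem 7.1; PS] gives the following.

**Corollary 2.** *If such an $f$ is coherent, then every diffeomorphism $C^1$-close to $f$ is coherent and leaf conjugate to $f$.*

On unit tangent bundles we can say more.

**Theorem 3.** *Let $\Sigma$ be a closed orientable hyperbolic surface, and let $\psi$ be an orientation-preserving mapping class with no pseudo-Anosov component.*

* *(a) Suppose a power of $\psi$ is a product of Dehn twists about disjoint curves, all of the same handedness. Then every chain-transitive partially hyperbolic diffeomorphism of $T^1\Sigma$ inducing $\psi$ is coherent.*
* *(b) In all cases, some coherent partially hyperbolic diffeomorphism of $T^1\Sigma$ induces $\psi$.*
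* *(c) For suitable $\Sigma$ and $\psi$, a path of modelled diffeomorphisms inducing $\psi$ joins a coherent one to an incoherent one.*

Part (a) applies to the volume-preserving ergodic examples on $T^1\Sigma$ from [BGP]. So Pujals' original conjecture fails even for diffeomorphisms that are both transitive and coherent. Part (b) is the converse, for mapping classes, of the theorem of [BFFP2]. Part (c) shows that the periodic point condition in Theorem 1 cannot be dropped. It also shows that coherence is not a closed property, in contrast with the isotopy classes of Anosov maps of $\mathbb T^3$ [Po].

We use Theorem FP as an input. We do not treat non-transitive model flows.

## 2. Preliminaries

In Theorem 1, (3)⇒(2) is trivial. If (2) holds, uniqueness makes the branching foliations true foliations, so $h$ is injective. If (1) holds, then $f$ is coherent and the second half of (4) holds. It remains to prove that (1) implies twist type, and that (4) implies (1) and plaque expansivity.

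Injectivity of $h$, everywhere or over periodic points, is unaffected by finite covers and iterates. Plaque expansivity descends from a lifted iterate. So we assume the normal form. We also assume $\mathcal T\neq\emptyset$ until §6.

### The flow and the collapsing map

We take $\varphi$ smooth [Sh], use a metric adapted to $f$, and work in $\widetilde M$. Put $\Gamma=\pi_1(M)$, and let $\hat\Gamma$ be the group of all lifts of powers of $\beta$. The orbit space $\mathcal O$ is a plane with transverse stable and unstable foliations $\mathcal S,\mathcal U$. A stable leaf meets an unstable leaf at most once. Points on an orbit are ordered by the flow. An orbit is *periodic* if its stabilizer in $\Gamma$ is nontrivial.

The lifted map $h$ commutes with $\Gamma$, so it is at bounded distance from the identity and is proper. It intertwines each lift of $\beta^n$ with a lift of $f^n$. It is injective on orbits, and identifies the bifoliated plane $\mathcal O$ with the center leaf space [FP, §9.2; BFP]. We write $W^s_r,W^u_r$ for the local strong manifolds of $f$ of radius $r$, and record two consequences.

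**(H1)** Every point $z$ is interior to an arc $\alpha^s(z)$ in its weak stable leaf that projects injectively to $\mathcal O$ and satisfies $h(\alpha^s(z))\subset W^s_1(hz)$. Indeed, in the image leaf, the center curves near $hz$ cross $W^s_1(hz)$ transversally. If $g$ lifts a positive power of $\beta$, the arcs $g^n\alpha^s(z)$, $n\ge0$, therefore have bounded diameter. Arcs $\alpha^u(z)$ are defined symmetrically.

**(H2)** The leaves of a branching foliation through a point form a compact interval [BFP, §3]. Suppose $h^{-1}(x)$ is not a single point. After possibly inverting $f$ and reversing $\varphi$, a nondegenerate interval of center-unstable leaves passes through $x$. All these leaves contain $W^u_1(x)$. Intersecting them with the center-stable leaves that meet $W^u_1(x)$ gives a nonempty open set of orbits whose $h$-images meet $W^u_1(x)$.

We also use two standard facts about the lifted flow.

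**(F1)** An orbit meets a small flow box in at most one segment, and a weak leaf meets it in at most one plaque. Thus nearby points on one orbit differ by a short flow time. Also, arcs in a weak leaf with bounded diameter in $\widetilde M$ have bounded intrinsic diameter. If $e\ne e'$ lie in one weak stable leaf and $z\in e$, the intrinsic distance from $\varphi_{-t}z$ to $e'$ tends to infinity as $t\to\infty$.

**(F2)** For each $\eta>0$ there is $\eta_0>0$ with the following property. Let $p'\le q'$ be points of an orbit $e'$, within $\eta_0$ of points $p,q$ of an orbit $e$. Then each $y\in[p',q']$ is within $\eta$ of some $\bar y\in e$ with $\bar y\ge\varphi_{-1}p$. Indeed, the unique orbit $\mathcal S(e)\cap\mathcal U(e')$ passes near both $p$ and $q$, follows $e$ after $p$, and follows $e'$ before $q'$.

### Walls and lozenges

A *wall* is a lift of a torus of $\mathcal T$, and a *region* is a lift of a piece. They are the edges and vertices of a tree. Distinct walls are at least a fixed positive distance apart. A wall $P$ has stabilizer $A_P\cong\mathbb Z^2$ in $\Gamma$. For distinct walls of one region, the stabilizers intersect trivially in kind (H), and in the fiber group otherwise.

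For $g\in\hat\Gamma$, let $g_*$ be the corresponding lift of a power of $\Psi$. We say that $g$ preserves a wall or region if $g_*$ does. For lifts $g$ of $\beta^{\pm1}$, the distance between $g$ and $g_*$ is uniformly bounded.

The next three facts are due to Barbot and Fenley; see [Ba], [BaF, §§5–6] and [BM].

**(L1)** A *lozenge* is an open subset of $\mathcal O$ that the two foliations identify with $(0,1)^2$, with closure $[0,1]^2\setminus\{(0,1),(1,0)\}$. Its sides are half-leaves of its *corners* $(0,0)$ and $(1,1)$. It is determined by one corner and the quadrant it occupies there.

All our lozenges have nontrivial, hence infinite cyclic, stabilizer in $\Gamma$. A nontrivial element of the stabilizer acts freely on the open sides and as a saddle at each corner. Two lozenges preserved by the same nontrivial element of $\Gamma$ are equal or disjoint. A leaf contains at most one periodic orbit.

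**(L2)** A *chain* is a sequence of distinct lozenges $\mathcal L_i$, $i\in\mathbb Z$, with corners $o_i,o_{i+1}$, where the $o_i$ are distinct. It is a *line* if consecutive lozenges always share a stable side, or always share an unstable side.

Each $A_P$ preserves a chain, and acts on it by translations with infinite cyclic kernel. There are two possibilities. Either this chain is unique and is not a line, or there are exactly two such chains and both are lines. In the second case they fill a *scalloped region*. This is a product region $\mathbb R^2\subset\mathcal O$ in which their lozenges are $(i,i+1)\times\mathbb R$ and $\mathbb R\times(j,j+1)$. We call these the chains of $P$.

**(L3)** Each chain of $P$ is represented by an immersed Birkhoff torus with fundamental group $A_P$. Its $A_P$-invariant lift $B$ is the union of the corner orbits and of strips transverse to the flow. The strips meet each orbit in the lozenges exactly once, and meet no other orbit.

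An element of $\hat\Gamma$ preserving $P$ preserves each chain of $P$. It acts on the chain by a translation, because it preserves the orientations of both foliations. We say that it *fixes* the chain if this translation is zero, and *shifts* the chain otherwise.

Let $c$ be a periodic orbit, and let $\gamma$ be the generator of its stabilizer that moves $c$ forward. Call $c$ *crossing* if $\gamma$ translates along an axis in the tree. Each wall on this axis has a negative and a positive side. The backward end of $c$ goes arbitrarily far into the negative side, and the forward end into the positive side.

**Lemma 4.** *There is $R>0$ with the following properties. Here a point is called* deep *on a side of $P$ if it lies on that side at distance more than $R$ from $P$.*

*(a) The corners of the chains of $P$ lie within $R$ of $P$, and the orbits in their lozenges pass within $R$ of $P$. An orbit with deep points on both sides of $P$ lies in a lozenge of each chain of $P$. No orbit goes from deep on one side to deep on the other side and back.*

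*(b) Crossing orbits are dense in $\mathcal O$, and every region lies on the axis of one.*

*Proof.* The tori $B/A_P$ and $P/A_P$ are homologous in $\widetilde M/A_P$. Choose $R$ so that a 3-chain between them lies within $R$ of $P/A_P$; there are finitely many cases modulo $\Gamma$. A path with deep endpoints then has the same mod 2 intersection number with $B$ as with $P$. Now (a) follows from (L3).

Let $c$ be a periodic orbit in a lozenge of $P$, and let $z\in c$. If $d(\gamma^kz,P)$ were bounded for infinitely many $k$, a nontrivial power of $\gamma$ would lie in $A_P$. It would preserve the lozenge and fix the interior point $c$, contrary to (L1). So both ends of $c$ go arbitrarily far from $P$. They do so on opposite sides, since $c$ crosses $B$ once. Hence $c$ is crossing and $P$ lies on its axis. By transitivity, both the periodic orbits and the open union of these lozenges are dense. This gives (b). ∎

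For a crossing orbit $c$ with axis walls $(P_i)$, part (a) has two consequences, with constants independent of $c$.

**(W1)** A point of $c$ between $P_i$ and $P_{i+1}$ is within $R$ of the region they bound. To see this, apply (a) to the other walls of that region.

**(W2)** For each $r$ there is $k$ such that the following holds. If $y\in c$ precedes a point of $c$ within $r$ of $P_i$, then $y$ is deep on the negative side of $P_j$ for all $j\ge i+k$. To see this, apply (a) to a wall midway between $P_i$ and $P_j$.

Let $d_{su}(c,c')$ be the least number of stable and unstable segments in a path from $c$ to $c'$ in $\mathcal O$. This distance is $\hat\Gamma$-invariant. By local product structure, $d_{su}(c,c')\le C(d(z,z')+1)$ for $z\in c$ and $z'\in c'$. The next lemma is a variant of an estimate in [BF].

**Lemma 5.** *If $g$ shifts a chain of a wall and that chain is not a line, then $d_{su}(c,g^nc)$ grows at least linearly in $|n|$ for every $c$. In particular, $g$ fixes no orbit.*

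*Proof.* By (L1), the crosses $X_i=\mathcal S(o_i)\cup\mathcal U(o_i)$ are disjoint from one another and from the lozenges of the chain. By connectedness, the $X_j$ with $j<i$ lie in the quadrant of $o_i$ containing $\mathcal L_{i-1}$. Those with $j>i$ lie in the quadrant containing $\mathcal L_i$. A path from $\mathcal L_0$ to $\mathcal L_n$ therefore meets $X_1,\dots,X_n$.

Suppose a stable leaf meets $X_j$ and $X_k$, and let $j<i<k$. The leaf misses $\mathcal S(o_i)$, so $\mathcal L_{i-1}$ and $\mathcal L_i$ lie on the same side of $\mathcal S(o_i)$ and share an unstable side. The symmetric statement holds for unstable leaves. The chain is periodic and is not a line, so each leaf meets a bounded number of crosses. This proves the claim for $c$ in the chain, and the triangle inequality gives it for all $c$. ∎

## 3. Crossing a region

Fix an integer $q\ge1$ with the following two properties for every wall $P$.

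* The translation vectors of $A_P$ on the one or two chains of $P$ include $q\mathbb Z$ or $q\mathbb Z^2$, respectively.
* If the fiber of an adjacent Seifert region shifts a chain of $P$, its translation number divides $q$.

Such a $q$ exists, because in the scalloped case the map $A_P\to\mathbb Z^2$ is injective by (L1).

Let $c$ be crossing, and let $P_0,P_1$ be consecutive walls on its axis, bounding the region $Y$. Call $(c,Y)$ *obstructed* in either of the following cases:

* $Y$ is of kind (A);
* $Y$ is of kind (H), and $g_Y$ shifts a chain of $P_0$ or $P_1$ that is not a line.

**Lemma 6.** *If $(c,Y)$ is not obstructed, then $c$ lies in lozenges $\mathcal L_0$ of $P_0$ and $\mathcal L_1$ of $P_1$ such that either $\mathcal L_0=\mathcal L_1$, or a lift of $\beta^q$ preserves both lozenges and both walls. In kind (H), the lozenges are distinct and $g_Y$ preserves them.*

*Proof.* We first prove a claim: if $g\in\hat\Gamma$ preserves $P_0$ and $P_1$ and shifts none of their non-line chains, then it fixes a chain of each.

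Let $Z_i$ be the scalloped region of $P_i$ if there is one. Otherwise let $Z_i$ be the lozenge of $P_i$ containing $c$. Both sets are $g$-invariant product regions containing $c$, so $Z_0\cap Z_1$ is an invariant product of intervals.

Suppose, say, that $Z_0$ is scalloped and $g$ shifts both its chains. Invariance then forces $Z_0\subset Z_1$. Thus $Z_1$ contains the common sides of adjacent lozenges of $Z_0$, and these are entire half-leaves. A lozenge contains no half-leaf. In a scalloped region, every half-leaf lies in a common side of two adjacent lozenges. Hence $Z_1$ is scalloped and, by (L1), has the same chains as $Z_0$. Then $A_{P_0}$ and $A_{P_1}$ are commensurable, which is false. This proves the claim.

In kind (H), apply the claim to $g_Y$, which preserves every wall of $Y$. The two lozenges are distinct because $A_{P_0}\cap A_{P_1}=1$.

In kind (S), let $\zeta$ be the fiber. Let $g$ be a lift of $\beta$ that preserves $Y$ and acts trivially on the base group. Both $g$ and $\zeta$ preserve every wall of $Y$.

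If $\zeta$ fixes a chain of each $P_i$, the lozenges of these chains containing $c$ coincide, by (L1). Otherwise $\zeta$ shifts a chain of one of the two walls, and some $g^q\zeta^k$ fixes that chain. This element fixes the corners, so by Lemma 5 it shifts no non-line chain. Apply the claim to it. ∎

**Lemma 7.** *Suppose $g\in\hat\Gamma$ preserves distinct lozenges $\mathcal L,\mathcal L'$, and let $c\in\mathcal L\cap\mathcal L'$. Then $g^{-n}c$ converges, as $n\to\infty$, to a fixed point of $g$ in $\overline{\mathcal L}\cap\overline{\mathcal L'}$.*

*Proof.* On each square, $g$ acts as a product of increasing maps, so the sequence converges in each square. If it does not converge in $\mathcal O$, it tends to a missing vertex of both squares.

The orbits $\mathcal S(c)\cap\mathcal U(g^{-n}c)$ lie in both lozenges, and would then converge to a point on an unstable side of each. A leaf contains only one periodic orbit. So the lozenges would share a corner and a quadrant, and would be equal. ∎

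**Corollary 8.** *$\beta$ is of twist type if and only if no pair $(c,Y)$ is obstructed.*

*Proof.* Lemma 5 gives the forward implication. Lemmas 4(b), 6 and 7 give the converse. ∎

## 4. A conjugacy forces twist type

Assume that $h$ is a homeomorphism. We use it to regard the strong leaves of $f$ as curves in the weak leaves of $\varphi$.

**Lemma 9.** *Let $c$ be crossing, $z\in c$, $P$ a wall on the axis of $c$, and $g$ a lift of $\beta$. For all large $n$, the point $g^{-n}z$ lies on the negative side of $g_*^{-n}P$.*

*Proof.* The weak unstable leaf of a corner is dense in $M$. So every arc $W^s_1(y)$ contains a point $y'$ that is backward asymptotic to a corner. By compactness of $M$, we can choose $y'$ so that its backward ray stays within a uniform distance of a single wall. That ray is then separated from $y$ by a uniformly bounded number of walls. The forward rays of $y$ and $y'$ stay a uniformly bounded distance apart.

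Take a wall $P'$ on the axis far before $P$, and a lozenge $\mathcal L\ni c$ of $P'$. Put $y=g^{-n}z$. For large $n$, the arc $g^nW^s_1(y)$ is so short that all its orbits lie in $\mathcal L$. Hence the orbit of $y'$ lies in $g^{-n}\mathcal L$, and passes within $R$ of $g_*^{-n}P'$.

If it does so before $y'$, then $y$ is a bounded number of walls from $g_*^{-n}P'$. If it does so after $y'$, then $y$ precedes a point at bounded distance from $g_*^{-n}P'$, and (W2) applies. The bounds do not depend on $P'$ or $n$. Taking $P'$ far enough back proves the lemma. ∎

Suppose now that $(c,Y)$ is obstructed. Let $G\subset\Gamma$ and $\hat G\subset\hat\Gamma$ be the stabilizers of $Y$. Let $g\in\hat G$ be a lift of $\beta$, with $g=g_Y$ in kind (H). We define a homomorphism $\theta$ from $\hat G$ onto a lattice in $\mathrm{PSL}_2(\mathbb C)$.

* In kind (H), $\theta$ is the projection $\hat G=G\times\langle g\rangle\to G$.
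* In kind (A), $\theta$ is the quotient by the fiber. Its image is the group of a pseudo-Anosov mapping torus, which is a lattice by Thurston's theorem.

In both cases, the images of the stabilizers of $P_0$ and $P_1$ fix distinct parabolic points $\xi_0$ and $\xi_1$.

Given $N$, choose $z\in c$ so that $g^{-N}z$ is on the positive side of $g_*^{-N}P_1$. Put $y_n=g^{-n}z$. By Lemma 9 there are $N\le n_1<n_2$ such that:

* $y_{n_1}$ is on the closed positive side of $g_*^{-n_1}P_1$;
* $y_{n_2}$ is on the closed negative side of $g_*^{-n_2}P_0$;
* for $n_1<n<n_2$, the point $y_n$ lies between $g_*^{-n}P_0$ and $g_*^{-n}P_1$.

All bounds below are independent of $N$. Since $g^{\pm1}$ is at bounded distance from $g_*^{\pm1}$, the points $y_{n_1}$ and $y_{n_2}$ are at bounded distance from the respective walls. By (W1), all $y_n$ with $n_1\le n\le n_2$ are at bounded distance from $Y$.

Fix $y_*\in Y$. Choose $\lambda_n\in G$ with $d(y_n,\lambda_ny_*)$ bounded, and put $w_n=g^n\lambda_n$. These elements have three properties.

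1. The increments $w_n^{-1}w_{n+1}=\lambda_n^{-1}g\lambda_{n+1}$ are lifts of $\beta$ that move $y_*$ a bounded distance. So they lie in a finite set.
2. The walls $(w_{n_1})_*^{-1}P_1$ and $(w_{n_2})_*^{-1}P_0$ are at bounded distance from $y_*$. So $w_{n_1}\in\mathrm{Stab}(P_1)F$ and $w_{n_2}\in\mathrm{Stab}(P_0)F$ for a finite set $F\subset\hat G$.
3. The word length $|\theta(w_n)|$ is at least linear in $n$. In kind (A), this holds because $\theta(w_n)$ maps to $n$ under the fibration homomorphism to $\mathbb Z$. In kind (H), we have $\theta(w_n)=\lambda_n$, and $d(y_*,y_n)$ is at least linear in $n$ by Lemma 5.

Floyd [Fl] proved that $d_{\mathbb H^3}(0,w0)\ge2\log|w|-\mathrm{const}$ for the elements $w$ of a geometrically finite Kleinian group. Work in the ball model. By property 3, the point $\theta(w_n)0$ is within Euclidean distance $O(n^{-2})$ of the sphere. By property 1, consecutive points are at Euclidean distance $O(n^{-2})$. Summing gives
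$$\|\theta(w_{n_1})0-\theta(w_{n_2})0\|=O(1/N).$$

By property 2, these two points lie in fixed horoballs at $\xi_1$ and $\xi_0$. As $N\to\infty$ they therefore tend to $\xi_1$ and $\xi_0$, which are distinct. This is a contradiction. By Corollary 8, $\beta$ is of twist type.

## 5. Condition (4) implies conjugacy and plaque expansivity

Assume (4), and note that it is symmetric under inverting $f$. We will show that backward iteration carries each point of a crossing orbit back through every wall, even when small errors along the orbit are allowed.

**Lemma 10.** *Let $c$ be crossing, with forward generator $\gamma$. There are lozenges $\mathcal L_j\ni c$, lifts $g_j$ of $\beta^q$, and walls $Q_j$ on the axis, for $j\in\mathbb Z$, such that:*

* *$g_j$ preserves $\mathcal L_j$, $\mathcal L_{j+1}$ and $Q_j$;*
* *the limit $e_j=\lim_{n\to\infty}g_j^{-n}c$ exists;*
* *for some $m\ge1$, the element $\gamma$ carries the data of index $j$ to the data of index $j+m$.*

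*Proof.* Apply Lemma 6 to each region on the axis, making the choices $\gamma$-equivariantly. This assigns to each wall $P$ two lozenges containing $c$, one from each adjacent region. If they differ, they belong to the two chains of $P$. By the choice of $q$, some lift of $\beta^q$ preserves $P$ and fixes both chains.

List all these lozenges in order, and delete consecutive repetitions. A bi-infinite periodic list remains, since $\gamma$ preserves no lozenge containing $c$. Lemma 7 gives the limits. ∎

For the rest of this section, replace $f,\beta$ by $f^q,\beta^q$.

Call $(g,e)$ *non-contracting* if $g$ is a lift of $\beta$ with $ge=e$, and there are arbitrarily short nondegenerate intervals $J\subset\mathcal S(e)$, with endpoint $e$, such that $g^{-1}J\subset J$.

Every pair $(g_j,e_j)$ is non-contracting. There are two cases.

* Suppose $c\notin\mathcal U(e_j)$. For large $n$, the points $\mathcal S(e_j)\cap\mathcal U(g_j^{-n}c)$ form a nonconstant $g_j^{-1}$-orbit converging to $e_j$. They provide the intervals.
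* Suppose $c\in\mathcal U(e_j)$. Then $g_j$ preserves $\mathcal U(c)$, so it fixes the periodic orbit $c$ and commutes with $\gamma$. Thus $e_j=c$. Let $J$ be one half of $\mathcal S(c)\cap\overline{\mathcal L_j}$. Then $g_j$ preserves all the intervals $\gamma^{-k}J$, and these shrink to $c$.

The next lemma is the only place where the periodic point hypothesis is used. Its first step is the mechanism behind the incoherence proof in [BFFP2].

**Lemma 11.** *There is $\delta>0$ such that $g^{-1}z\le\varphi_{-\delta}z$ for every non-contracting pair $(g,e)$ and every $z\in e$.*

*Proof.* *Step 1.* Suppose a lift $g$ of $\beta$ fixes a point $z$ on an orbit $e$. Then $hz$ projects to a periodic point, so $h^{-1}(hz)=\{z\}$. For $y\in\alpha^s(z)$ we have $h(g^ny)\to hz$, and hence $g^ny\to z$ by properness.

Thus $e$ is attracting for $g$ in $\mathcal S(e)$. Similarly it is repelling in $\mathcal U(e)$. So $e$ is an isolated fixed point of $g$ in $\mathcal O$, and the pair $(g,e)$ fails to be non-contracting.

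*Step 2.* Let $(g,e)$ be non-contracting. By Step 1, $g$ moves all points of $e$ in the same direction. Suppose it moves them backward. Fix $z\in e$, and choose $J$ inside the projection of $\alpha^s(z)$. The arcs $g^n\alpha^s(z)$ have bounded diameter, and they meet every orbit of $J$ because $J\subset g^nJ$. They contain the points $g^nz$, which tend to the backward end of $e$. This contradicts (F1). So $g$ moves all points of $e$ forward.

*Step 3.* If no $\delta$ works, there are non-contracting pairs $(g^{(k)},e^{(k)})$ and points $z_k\in e^{(k)}$ with $d(g^{(k)}z_k,z_k)\to0$. Conjugating by $\Gamma$ and passing to a subsequence, we may assume $z_k\to z$. By discreteness we may also assume that $g^{(k)}=g$ is constant. Then $gz=z$, and the $g$-fixed orbits $e^{(k)}$ converge to the orbit of $z$. By Step 1, they eventually equal that orbit, which does not form a non-contracting pair with $g$. This is a contradiction. ∎

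Fix a lift $b$ of $\beta$. A *walk* over $c\in\mathcal O$ is a sequence $x_n\in b^{-n}c$, $n\ge0$, such that
$$x_{n+1}=\varphi_{t_n}b^{-1}x_n,\qquad |t_n|\le\delta/4 .$$

**Proposition 12.** *Let $(x_n)$ be a walk over a crossing orbit $c$, and let $P$ be a wall on the axis of $c$. For all large $n$, the point $x_n$ is deep on the negative side of $b_*^{-n}P$.*

*Proof.* Use the data of Lemma 10. Put $y^j_n=g_j^{-n}b^nx_n\in g_j^{-n}c$. This point is a deck translate of $x_n$, so
$$y^j_{n+1}=\varphi_{t_n}g_j^{-1}y^j_n .$$
For each $a\in e_j$, choose points $a_n\in g_j^{-n}c$ converging to $a$, and make these choices $\gamma$-equivariantly. Say that $(j,a)$ is *passed* if $y^j_n\le a_n$ for all large $n$.

*Step 1: some pair is passed.* By Lemma 11 and (F1), there is $n_0$ such that $\varphi_{\delta/4}g_j^{-1}a_n\le a_{n+1}$ for $n\ge n_0$. So if $y_n^j\le a_n$ holds for one $n\ge n_0$, then $(j,a)$ is passed.

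The same $n_0$ works for all the pairs $(j+km,\gamma^ka)$. For these pairs, the inequality at time $n_0$ reads $b^{n_0}x_{n_0}\le\gamma^kg_j^{n_0}a_{n_0}$ on $c$. It holds for large $k$.

*Step 2: a criterion.* By uniform continuity, (F1) and Lemma 11, there is $\eta>0$ with the following property. If $y^j_n$ and $y^j_{n+1}$ are within $\eta$ of points $\bar y_n$ and $\bar y_{n+1}$ of $e_j$, then
$$\bar y_{n+1}\le\varphi_{\delta/2}\,g_j^{-1}\bar y_n\le\varphi_{-\delta/2}\,\bar y_n. \tag{$*$}$$
Take the corresponding $\eta_0$ from (F2).

Suppose that for all large $n$ we have $y_n^j\le p_n$, for some point $p_n\in g_j^{-n}c$ within $\eta_0$ of $e_j$. We claim that $(j,a)$ is then passed for every $a\in e_j$. If not, Step 1 gives $a_n<y^j_n\le p_n$ for all large $n$. By (F2), $y^j_n$ is within $\eta$ of a point $\bar y_n\in e_j$ with $\bar y_n\ge\varphi_{-1}a$. This contradicts $(*)$.

In particular, if $(j,a)$ is passed for one $a$, it is passed for all $a$. We then say that $j$ is passed.

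*Step 3: if $j$ is passed, so is $j-1$.* Write $g_{j-1}=\nu g_j$, where $\nu\in\Gamma$ preserves $\mathcal L_j$. The map $g_j$ normalizes the cyclic stabilizer of $\mathcal L_j$ and preserves the direction of its corner orbits. So it commutes with $\nu$. With $c_n=g_{j-1}^{-n}c$, we therefore have
$$c_n\to e:=e_{j-1},\qquad \nu^nc_n\to e':=e_j .$$

We claim that there is $a'\in e'$ such that $\nu^ne$ passes within $\eta_0/2$ of $a'$ for all large $n$. This is clear if $\nu=1$.

Otherwise choose coordinates $(u,v)$ on $\overline{\mathcal L_j}$ in which $\nu$ pushes $u$ toward $1$ and $v$ toward $0$. If $u(e)>0$, then $u(e')=1$. If $v(e)<1$, then $v(e')=0$. Since $e\ne(0,1)$ and $e'\ne(1,0)$, exactly one of these two hypotheses holds. In either case, $\nu^ne$ converges to a corner $o$, and $e'$ lies on a leaf of $o$. So $e'$ is asymptotic to $o$ in one time direction, and any $a'\in e'$ close enough to $o$ works.

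Now put $p_n=\nu^{-n}a'_n\in c_n$. For large $n$, this point is within $\eta_0$ of $e$, and $y^{j-1}_n=\nu^{-n}y^j_n\le p_n$. By Step 2, $j-1$ is passed.

*Step 4: conclusion.* Fix $a\in e_0$. By Steps 1–3, the pair $(-km,\gamma^{-k}a)$ is passed for every large $k$. The distance from $\gamma^{-k}a$ to $Q_{-km}=\gamma^{-k}Q_0$ does not depend on $k$, and $g_{-km}$ preserves this wall.

Apply the deck transformation $b^{-n}g_{-km}^n$. We find that for large $n$, the point $x_n$ precedes a point within $d(a,Q_0)+1$ of $b_*^{-n}\gamma^{-k}Q_0$. Take $k$ large and apply (W2). ∎

**Lemma 13.** *There is no nonempty open set $\mathcal V\subset\mathcal O$ with a walk over each of its orbits such that any two of these walks stay a bounded distance apart.*

*Proof.* Suppose there is one. Choose a crossing orbit $c\in\mathcal V$. By density of weak unstable leaves, choose $c'\in\mathcal S(c)\cap\mathcal V$ that is backward asymptotic to a corner of some wall $P^*$. Take $P$ so far back on the axis of $c$ that $P^*$ lies many walls away on its positive side.

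For every $n$, the backward end of $b^{-n}c'$ is asymptotic to a corner of $b_*^{-n}P^*$, and its forward end is asymptotic to $b^{-n}c$. So both ends are deep on the positive side of $b_*^{-n}P$. By Lemma 4(a), the orbit $b^{-n}c'$ has no deep point on the negative side.

Now apply Proposition 12 to walls further and further back. The walk over $c$ is eventually on the negative side of $b_*^{-n}P$, at distance tending to infinity from that wall. So the walks over $c$ and $c'$ separate, a contradiction. ∎

**Proof that $h$ is injective.** Suppose it is not. After possibly inverting $f$, (H2) gives a point $x$, an open set $\mathcal V$, and points $z(c)\in c$ with $h(z(c))\in W^u_1(x)$ for all $c\in\mathcal V$. The sequences $b^{-n}z(c)$ are walks that stay a bounded distance apart. This contradicts Lemma 13.

**Proof of plaque expansivity.** Identify $f$ with $\beta$ through $h$. Two $\varepsilon$-close center pseudo-orbits lift to $\varepsilon$-close sequences $v_n\in b^{-n}c_1$ and $v'_n\in b^{-n}c_2$, $n\in\mathbb Z$. If $c_1=c_2$, we are done by (F1). Otherwise we may assume, by symmetry, that $\mathcal U(c_1)\ne\mathcal U(c_2)$. Let $J\subset\mathcal S(c_1)$ be the interval from $c_1$ to $\mathcal S(c_1)\cap\mathcal U(c_2)$.

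Fix a small $\rho$, and take $\varepsilon\ll\rho$. Let $c_3\ne c_1$ be an orbit meeting $W^u_\rho(v_0)$. By induction, $b^{-n}c_3$ meets $W^u_\rho(v_n)$ for all $n\ge0$. Indeed, $f^{-1}$ contracts unstable arcs by a definite factor, while center holonomy along an $\varepsilon$-jump changes their length by an amount that tends to $0$ with $\varepsilon$.

Let $\mathcal V$ be the open rectangle spanned by $J$ and the interval $[c_1,c_3]\subset\mathcal U(c_1)$. By local product structure, every orbit of $b^{-n}\mathcal V$ passes within $\rho'$ of $v_n$, where $\rho'\to0$ as $\rho\to0$. Choose such a nearby point on each of these orbits. For small $\rho$, this gives walks over all orbits of $\mathcal V$ that stay a bounded distance apart. This contradicts Lemma 13.

## 6. The case without tori

Here the theorem reduces to known results.

Suppose (1) holds. Kind (A) is excluded by [BFFP2]. In kind (H), an iterate of $f$ is a discretized Anosov flow [BFFP1], so a power of $g_Y$ fixes every orbit. Hence $\beta$ is of twist type.

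Conversely, suppose $\beta$ is of twist type. We check that a power of $\beta$ is trivial. By [BG], a self orbit equivalence homotopic to the identity is either trivial or equivalent to a nonzero power of the one-step-up map of a skew $\mathbb R$-covered flow.

* In kind (H), the second alternative would make $g_Y$ act freely on $\mathcal O$. So $\beta$ is trivial.
* On a torus bundle, the flow is a suspension and a power of $\beta$ is homotopic to the identity. That power is trivial.
* In kind (S), the flow is orbit equivalent to a finite cover of a geodesic flow [Gh]. A lift of $\beta$ acting trivially on the base group acts on $\mathcal O$ as a deck transformation over the space of oriented geodesics. Some power of this lift, composed with a power of the fiber, fixes every orbit.

An iterate of $f$ is therefore a discretized Anosov flow [BFP, §5]. It is coherent and plaque expansive by [Ma], and (1) follows from uniqueness of the branching foliations. This completes the proof of Theorem 1. ∎

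## 7. Unit tangent bundles

Let $f$ be a modelled diffeomorphism of $T^1\Sigma$ inducing $\psi$. Since $\psi$ has no pseudo-Anosov component, $\beta$ is of twist type. By [Gh], $\varphi$ is orbit equivalent to the geodesic flow. In the cover $T^1\mathbb H^2$, its orbits correspond to pairs of distinct endpoints in $\partial\mathbb H^2$. Lifts of $\beta^n$ act on them through the boundary maps of lifts of $\psi^n$.

Some power $\tau=\psi^k$ is a product of nonzero powers of Dehn twists about the curves of a geodesic multicurve $\mu$, possibly empty. Let $X$ be a component of $\mathbb H^2\setminus\tilde\mu$. Write $\partial_\infty X$ for its limit set, and call the complementary open arcs its *gaps*. Let $\tau_X$ be the lift of $\tau$ that fixes $\partial_\infty X$ pointwise.

The map $\tau_X$ has no periodic point in a gap. Indeed, it acts on the limit set of the adjacent component as a nontrivial translation along the common boundary geodesic.

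**Lemma 14.** *Suppose $f$ is incoherent. Then there is a component $X$ with the following two properties.*

* *The lift of $\beta^k$ to $T^1\mathbb H^2$ corresponding to $\tau_X$ fixes a point on an orbit with both endpoints in $\partial_\infty X$.*
* *The map $\tau_X$ moves some points of $\partial\mathbb H^2$ clockwise and others counterclockwise.*

*Proof.* By Theorem 1, some periodic point $x$ has more than one preimage. Inverting $f$ if necessary, we may assume that a nondegenerate interval of center-unstable leaves passes through $x$. Let $g$ be a lift of a positive power of $\beta^k$ whose associated lift of the power of $f$ fixes a lift of $x$.

An extreme center-stable leaf through this point corresponds to a $g$-invariant stable leaf in $\mathcal O$. Backward endpoints identify that leaf with $\partial\mathbb H^2$ minus its forward endpoint. The orbits in it whose images contain the point form a nondegenerate compact interval $I$.

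The map $g$ fixes both endpoint orbits of $I$, and it fixes the preimages of the point on them. By (H1) at these preimages and properness of $h$, the interval $I$ attracts from both sides. So the boundary map of $g$ has three fixed points and moves points in both directions.

Consider the components $X$ such that no gap of $X$ contains two of these three points. At least one exists: repeatedly crossing into a gap containing two of them must terminate, because nested gaps shrink to a point. Two such components are separated only by geodesics ending at one of the three points, so there are finitely many. A power of $g$ preserves them all.

Choose one such $X$ for which the three points do not all lie in the closure of a single gap. If they do for a first choice, take its neighbor across that gap. On the circle, our power of $g$ equals $\lambda\tau_X^j$ for some $\lambda\in\pi_1(\Sigma)$ preserving $X$. It fixes those of the three points that lie in $\partial_\infty X$, and the endpoints of the gaps containing the others. Thus $\lambda$ has at least three fixed points, and $\lambda=1$.

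The endpoint orbits of $I$ therefore have their ideal endpoints in $\partial_\infty X$. They are preserved by the lift corresponding to $\tau_X$. A periodic point of an increasing map of a line is fixed, so this lift has the required fixed point. ∎

**Proof of Theorem 3(a).** On the limit set of any other component $X'$, the map $\tau_X$ is a composition of translations along the geodesics separating $X$ from $X'$. If all twists have the same handedness, these translations move points in the same circular direction. These limit sets are dense in the circle, so $\tau_X$ cannot move points in both directions. By Lemma 14, $f$ is coherent. ∎

### A construction

We use a continuous-time, variable-speed version of the construction in [BGHP]. Represent $\psi$ by a diffeomorphism. Choose a smooth path $\sigma_t$, $0\le t\le1$, of hyperbolic metrics with $\sigma_1=\psi^*\sigma_0$, constant outside a compact set $K\subset\Sigma$.

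Identify all the unit tangent bundles with the bundle of directions. Let $(U^+_t,G_t,U^-_t)$ be the frame of unstable horocyclic, geodesic and stable horocyclic vector fields of $\sigma_t$. For a smooth function $V>0$ on $\Sigma$, let $\Phi_V$ be the time-one map of the time-dependent field $VG_t$, and put
$$f_V=D\psi\circ\Phi_V .$$

The map $D\psi$ carries the frame at time $1$ to the frame at time $0$. In the moving frame, the variational equation is
$$\dot v=\big(V\operatorname{diag}(1,0,-1)+E\big)v,\qquad \|E\|\le C\,\mathbf 1_K+|dV|,$$
where $C$ bounds the time derivative of the frame.

Fix a small absolute constant $\kappa>0$, and suppose that $\|E\|\le\kappa V$ everywhere. Then the standard cones of aperture $O(\kappa)$ around the unstable line and the center-unstable plane are strictly forward invariant, and vectors in the first are expanded. The symmetric statements hold backward. So $f_V$ is partially hyperbolic, with bundles $O(\kappa)$-close to those of the geodesic flow.

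In particular, complete center-stable and center-unstable surfaces are uniformly transverse to the fibers, so their lifts are bi-Lipschitz to $\mathbb H^2$. By shadowing, lifted center curves lie within distance $1$ of geodesic flow lines and are uniform quasigeodesics. These are the hypotheses of [FP, Theorem 3.3], and the model flow is transitive by [Gh]. Hence $f_V$ is modelled.

**Proof of Theorem 3(b).** Take $V\equiv L$, a large constant, and suppose that $f_L$ is incoherent. Extend the path of metrics by $\sigma_{t+1}=\psi^*\sigma_t$. Let $\tilde\Phi$ be the lifted evolution of $LG_t$ over $0\le t\le k$.

By Lemma 14, some map $D\tau_X\circ\tilde\Phi$ fixes a vector on a center leaf with endpoints in $\partial_\infty X$. The base point $p$ of this vector is within distance $1$ of the convex set $\overline X$. The map $\tau_X$ commutes with the stabilizer of $X$, which acts cocompactly on $\overline X$. There are finitely many components $X$ modulo $\pi_1(\Sigma)$. So $d(p,\tau_X^{-1}p)$ is bounded independently of $L$.

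On the other hand, fix a large $r$. As $L\to\infty$, the portions of a trajectory over time intervals of length $r/L$ become uniformly close to $\sigma_t$-geodesic segments of length $r$. The metrics $\sigma_t$, $0\le t\le k$, are uniformly bi-Lipschitz. By the local-to-global principle, the trajectory is a quasigeodesic with constants independent of $L$. Its endpoints are $p$ and $\tau_X^{-1}p$, so their distance tends to infinity with $L$.

This contradiction shows that $f_L$ is coherent for all large $L$. ∎

**Proof of Theorem 3(c).** Let $B$ be a compact orientable hyperbolic surface with two geodesic boundary circles of equal length. Choose a simple geodesic arc orthogonal to both, and let $\ell$ be its length. Glue $m$ copies $B_i$ of $B$ cyclically, matching the arcs. The resulting surface $\Sigma'$ has an isometry $r$ of order $m$ with $r(B_i)=B_{i+1}$. It translates the closed geodesic $\omega$ formed by the arcs through distance $\ell$.

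Take an annulus $\omega\times[-2,2]$, with coordinates $(x,y)$, on which $r$ acts by translation in $x$. Take a small disc $\Delta$ in the interior of $B_0$, contained in $\omega\times(0,1)$. Let $\chi$ be a bump function supported in the annulus and in the interior of $B_{-1}\cup B_0$, equal to $1$ near the track from $r^{-1}\Delta$ to $\Delta$.

Let $\psi$ be $r^{-1}$ followed by the time-$\ell$ map of $\chi\,\partial_x$. Then $\psi$ is the identity near $\Delta$. Attach a handle in $\Delta$ to obtain $\Sigma$, and extend $\psi$ by the identity.

*The mapping class.* Interpolate linearly from $\chi$ to a bump function of $y$ alone that equals $1$ on $[-1,1]$. This isotopes $\psi$ to a map $\psi'$ that is the identity on the subsurface $X_0$ consisting of $\omega\times[-1,1]$ and the handle. The power $(\psi')^m$ is a product of two opposite Dehn twists about the boundary curves of $X_0$. So $\psi$ has no pseudo-Anosov component.

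*The metrics.* Give the enlarged block $B_0$ a hyperbolic metric with the same boundary collars, and keep the metric on the other blocks. Call the result $\sigma_0$. The metrics $\sigma_0$ and $\psi^*\sigma_0$ differ only inside $K=B_0\cup B_1$. Using Fenchel–Nielsen coordinates relative to the boundary of $K$, join them by a path that is constant outside $K$. The data on $K$, and hence the constant $C$, do not depend on $m$.

*The speed.* Fix $L\ge\max(\ell,C/\kappa)$. Let $p\in\omega$ lie in the block farthest from $B_0$. For large $m$ there is a smooth function $V\ge\ell$ such that:

* $V=L$ near $K$;
* $V=\ell$ on the ball of radius $2\ell$ about $p$;
* $|dV|\le\kappa\ell$ everywhere.

The condition $\|E\|\le\kappa V$ holds for this function, for each function $(1-s)V+sL$ with $0\le s\le1$, and for every constant larger than $L$. By the proof of (b), this gives a path of modelled diffeomorphisms from $f_V$ to a coherent one.

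*Incoherence of $f_V$.* The forward tangent vector to $\omega$ at $p$ is fixed by $f_V$, since $\Phi_V$ advances it by $\ell$ and $D\psi$ moves it back by $\ell$. Take the lift of $f_V$ to $T^1\mathbb H^2$ that fixes a lift of this vector.

Under the isotopy above, the corresponding lift of $\psi$ becomes the lift of $\psi'$ that is the identity on a lift of $X_0$. Its fixed set at infinity is therefore exactly a Cantor set $\partial_\infty X$. So the corresponding lift of $\beta$ has no isolated fixed orbit.

If $f_V$ were coherent, $h$ would be a homeomorphism, and this lift of $\beta$ would fix a point. By Step 1 of Lemma 11, the orbit of that point would be an isolated fixed orbit. Hence $f_V$ is incoherent. ∎
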